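# Nonrepetitive colouring of bounded-degree graphs: sharp asymptotics and a smaller error term

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that graphs of maximum degree $\Delta$ have nonrepetitive vertex, edge and total colourings from any lists of size $\Delta^2+O(\Delta^{23/14}\log\Delta)$. The best previous error term was of order $\Delta^{5/3}$. We also show that the main term is optimal: random $\Delta$-regular graphs need $\Delta^2-O(\Delta\log^2\Delta)$ vertex colours and more than $(\Delta-1)^2$ edge colours. This disproves the conjecture of Alon, Grytczuk, Hałuszczak and Riordan that $O(\Delta)$ edge colours suffice.

## 1. Introduction

A sequence is *nonrepetitive* if it has no two identical consecutive blocks. The *Thue number* $\pi(G)$ is the least number of colours in a vertex colouring under which every path is nonrepetitive. The *Thue index* $\pi'(G)$ is its analogue for edge colourings. The *total Thue number* $\pi_T(G)$ [13] concerns colourings of both vertices and edges. Here the vertex sequence, the edge sequence and the alternating vertex–edge sequence of every path must all be nonrepetitive. The list versions are $\pi_{\rm ch}$, $\pi'_{\rm ch}$ and $\pi_{T\rm ch}$. The largest of these six parameters is $\pi_{T\rm ch}$. All logarithms are natural.

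**Previous upper bounds.** Alon, Grytczuk, Hałuszczak and Riordan [1] proved $\pi,\pi'=O(\Delta^2)$. Dujmović, Joret, Kozik and Wood [6] proved $\pi_{\rm ch}\le\Delta^2+O(\Delta^{5/3})$. Refining [9], Rosenfeld [12] obtained
$$\pi_{\rm ch}\le\Delta^2+\tfrac{3}{2^{2/3}}\Delta^{5/3}+O(\Delta^{4/3}),\qquad \pi'_{\rm ch}\le\pi_{T\rm ch}\le\Delta^2+\tfrac{3}{2^{1/3}}\Delta^{5/3}+O(\Delta^{4/3}).$$
The approaches in [3, 14, 15] also give an error term of order $\Delta^{5/3}$.

**Previous lower bounds.** There are graphs with $\pi=\Omega(\Delta^2/\log\Delta)$ [1]. For $\pi'$, to my knowledge only linear lower bounds were known, and a linear upper bound was conjectured in [1]. Rosenfeld [12] remarks that even the leading coefficient of his bound might not be optimal. See [15] for a survey.

We lower the exponent of the error term and show that the leading term cannot be improved.

**Theorem 1.** For all sufficiently large $\Delta$, every graph $G$ of maximum degree at most $\Delta$ satisfies
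$$\pi_{T\rm ch}(G)\le\Delta^2+3\Delta^{23/14}\log\Delta .$$

**Theorem 2.** There is an absolute constant $C$ such that, for every fixed $d\ge3$, a uniformly random $d$-regular graph $G$ on $n$ vertices asymptotically almost surely (a.a.s.) satisfies
$$\pi'(G)\ge(d-1)^2+1\qquad\text{and}\qquad\pi(G)\ge d^2-Cd\log^2d .$$

**Corollary.** For each of the six parameters, the maximum over graphs of maximum degree $\Delta$ is $(1+o(1))\Delta^2$.

Section 2 proves Theorem 1, and Sections 3 and 4 prove Theorem 2. The two proofs are independent and have separate notation.

## 2. The upper bound

We use an induction in the style of the Local Lemma and of [12]. Those arguments bound the probability of a repetition by discarding every constraint that meets one of its halves. We pay for only a small fraction of most such constraints. This is possible because the colours forbidden at two given elements are usually almost disjoint.

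### 2.1 Tracks

Asymptotic notation in this section refers to $\Delta\to\infty$. Put
$$K=\Delta^{1/14},\quad T=K^5,\quad\delta=\frac{T^2}{\Delta}=K^{-4},\quad\tau=\frac1{K^3\Delta},$$
$$\varepsilon=\frac{\log\Delta}{T},\quad\beta=e^{\varepsilon}\Delta^2,\quad k=\lceil e^{\varepsilon}\beta\rceil .$$
It suffices to colour $G$ from lists of size exactly $k$.

An *element* is a vertex or an edge. A *track* is the vertex sequence or the edge sequence of a path. A track with $s+1$ elements has $s$ *steps*. From a given element there are at most $2\Delta$ choices for the first step and at most $\Delta$ for each later step.

Let $\Delta^sp_s(x,y)$ be the number of $s$-step tracks from $x$ to $y$. Then $p_s$ is symmetric, and $p_s\le1/\Delta$ for $s\ge1$. For disjoint edges $x,y$ we have $p_s(x,y)\le4/\Delta^2$.

A track $Q=x_1\dots x_ty_1\dots y_t$, considered up to reversal, has two *halves* and $t$ *rungs* $x_iy_i$. Write $M(Q)$ for its set of rungs, and give $Q$ the weight $w(Q)=\beta^{-t}$. Call $Q$ *short* if $t\le T$, and *long* otherwise.

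Each element lies in $O(t\Delta^{2t-1})$ tracks with $2t$ elements. So the short tracks through it have total weight $O(\delta)$. The long ones have total weight $O(\Delta^{-1}\sum_{t>T}te^{-\varepsilon t})=O(\delta/\Delta)$.

An element $o$ is *near* a short track $Q$ if
$$o\in Q,\qquad\text{or}\qquad\sum_{y\in Q}\sum_{1\le s\le T}p_s(y,o)>\tau,\qquad\text{or}\qquad\max_{y\in Q}\sum_{1\le s\le T}s\,p_s(y,o)>\tau .$$
Let $r(x,o)$ be the total weight of the short tracks $Q\ni x$ such that $o$ is near $Q$.

**Lemma 3.** For every element $x$, $\ \sum_o\big(r(x,o)+r(o,x)\big)=O(\Delta^2/T)$.

*Proof.* First let $x$ be an edge. Since $8T^2/\Delta^2\le\tau$, an edge near $Q$ shares a vertex with an edge of $Q$. Thus only $O(T\Delta)$ edges are near any given $Q$, and the tracks to which $x$ is near have total weight $O(\Delta\delta)$. The sum is therefore $O(T\Delta\delta)=O(\Delta^2/T)$.

Now let $x$ be a vertex. Let $A$ be $e^{-1/T}/\Delta$ times the adjacency matrix, and put $g=\sum_{s\ge0}A^s$ and $h=g^2=\sum_{s\ge0}(s+1)A^s$. The matrix $h$ is symmetric and has row sums $O(T^2)$.

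Let $(\xi_i)$ be the walk from $x$ that moves to each neighbour with probability $1/\Delta$ and is otherwise killed. Functions of a killed walk are taken to be zero. We have $\mathbb E\sum_{i\le2T}g(\xi_i,o)\le e^2h(x,o)$. Since $Ah\le h$ entrywise, $e^{-i/T}h(\xi_i,o)$ is a nonnegative supermartingale. By Markov's inequality and the maximal inequality, the event
$$\sum_{i\le2T}g(\xi_i,o)>\frac\tau{2e}\qquad\text{or}\qquad\max_{i\le2T}h(\xi_i,o)>\frac\tau e$$
has probability $O(h(x,o)/\tau)$.

If $o$ is near $Q\ni x$, then following one of the two arms of $Q$ from $x$ forces this event. So there are $O(t\Delta^{2t-1}h(x,o)/\tau)$ such tracks with $2t$ elements, and $r(x,o)=O(\delta h(x,o)/\tau)$. The required sum is $O(\delta T^2/\tau)=O(\Delta^2/T)$. ∎

### 2.2 Bad events

Colour the elements independently and uniformly from their lists. For every pair $f=\{x,y\}$ of elements, fix a bijection between their lists that is the identity on common colours, as in correspondence colouring [7]. Also toss an independent coin for $f$, which shows heads with probability
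$$\rho_f=1-\exp\big(-2r(x,y)-2r(y,x)\big).$$
Let $J_f$ be the event that the two colours correspond and the coin shows tails. Let $R_f$ be the event that they correspond and it shows heads. For a set $F$ of pairs, put $J_F=\bigcap_{f\in F}J_f$.

There are three kinds of bad event:

- $J_{M(Q)}$ for each track $Q$ with an even number of elements. It has weight $w(Q)$, and we identify it with $Q$.
- The analogous event for each block of $2t$ consecutive terms of the alternating sequence of a path. It has weight $(2/k)^t$.
- $R_f$ for each pair $f$. It has weight $2\rho_f/k$.

A bad event *contains* the elements of its track, block or pair. If no bad event occurs, the colouring is a total Thue colouring.

Each element lies in $O(t\Delta^t)$ alternating blocks of length $2t$. Together with Lemma 3, this shows that the bad events containing a given element, other than short tracks, have total weight $O(1/T)$. All bad events containing it have total weight at most some $D=O(\delta)$.

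From now on, a *matching* is a set of disjoint pairs, each consisting of two vertices or of two edges. For such a pair $f$ and a bad event $B$, put $\theta(f,B)=0$ if $B$ contains neither element of $f$. Otherwise put

- $\theta(f,B)=1$ if $B$ is not a short track, or if $B$ contains one element of $f$ and the other is near $B$;
- $\theta(f,B)=1/K$ in all remaining cases.

For a set $\Sigma$ of bad events, define
$$q_\Sigma(f)=\frac{1-\rho_f}{k}\exp\Big(\frac\varepsilon2+2\sum_{B\in\Sigma}\theta(f,B)w(B)\Big),\qquad q_\Sigma(F)=\prod_{f\in F}q_\Sigma(f).$$
The factor $1-\rho_f$ compensates for the short tracks with $\theta=1$. Since $D/K=O(1/T)=o(\varepsilon)$, we obtain
$$e^{\varepsilon/2}\,\mathbb P(J_f)\le q_\Sigma(f)\le k^{-1}e^{\varepsilon/2+O(1/T)}\le1/\beta.\tag{1}$$

Let $\mathbb P_\Sigma$ denote probability conditioned on no event of $\Sigma$ occurring. Theorem 1 follows from part (a) of the next proposition.

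**Proposition 4.** For every set $\Sigma$ of bad events:

(a) with positive probability no event of $\Sigma$ occurs;

(b) $\mathbb P_\Sigma(J_M)\le q_\Sigma(M)$ for every matching $M$;

(c) $\mathbb P_\Sigma(B)\le w(B)$ for every bad event $B$.

### 2.3 The induction

Assume the proposition for all proper subsets of $\Sigma$. Part (c) for those subsets and the chain rule give (a). They also give, for every event $E$,
$$\mathbb P_{\Sigma_1}(E)\le e^{2w(\Sigma_1\setminus\Sigma_2)}\,\mathbb P_{\Sigma_2}(E)\qquad(\Sigma_2\subseteq\Sigma_1\subseteq\Sigma).\tag{2}$$
Suppose that $f$ is the only pair of $F$ containing $x$. Let $\Sigma_1-x$ be the set of events in $\Sigma_1$ that do not contain $x$. These events do not depend on the colour of $x$ or on the coin of $f$. Hence
$$\mathbb P_{\Sigma_1}(J_F)\le e^{2D}\,\mathbb P(J_f)\,\mathbb P_{\Sigma_1-x}(J_{F-f}).\tag{3}$$
As $e^{2D}\le2$, this proves (c) for alternating blocks. The same argument proves (c) for $R_f$. For tracks, (c) follows from (b) and (1).

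It remains to prove (b), which we do by induction on $|M|$. The case $M=\emptyset$ is trivial. Write $q=q_\Sigma$. If some $B\in\Sigma$ has $\sum_{f\in M}\theta(f,B)\ge1$, then (2) gives
$$\mathbb P_\Sigma(J_M)\le e^{2w(B)}q_{\Sigma\setminus\{B\}}(M)\le q(M).$$
Let $S$ be the set of elements covered by $M$. We may therefore assume the following.

> $(*)$ Every $B\in\Sigma$ that meets $S$ is a short track with $|B\cap S|<K$. For each $x\in B\cap S$, the $M$-partner of $x$ is not near $B$, and in particular is not in $B$.

Choose $f=\{u,u'\}\in M$, and put $\Sigma'=\Sigma-u-u'$. Let $E_u$ be the union of the events of $\Sigma$ containing $u$, and define $E_{u'}$ likewise. By $(*)$, no event of $\Sigma$ contains both $u$ and $u'$.

Condition on everything except the colours of $u,u'$ and the coin of $f$. Let $a$ and $a'$ be the proportions of colours at $u$ and $u'$ that cause $E_u$ and $E_{u'}$, respectively. Let $a''$ be the proportion of the $k$ corresponding colour pairs that cause both. The conditional probability of $J_f\setminus(E_u\cup E_{u'})$ is
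$$\mathbb P(J_f)(1-a-a'+a'')\le\mathbb P(J_f)(1-a)(1-a')+\mathbb P(J_f)a''.$$
Average over the outcomes in which $J_{M-f}$ holds and no event of $\Sigma'$ occurs, and normalise. This gives
$$\mathbb P_\Sigma(J_M)\le\mathbb P(J_f)\,\mathbb P_\Sigma(J_{M-f})+e^{4D}\,\mathbb P_{\Sigma'}(J_M\cap E_u\cap E_{u'}).$$
The first term is at most $e^{-\varepsilon/2}q(M)$, by (1) and induction. Since $1/T=o(\varepsilon)$, it suffices to prove
$$\mathbb P_{\Sigma'}(J_M\cap E_u\cap E_{u'})=O\big(q(M)/T\big).\tag{4}$$

### 2.4 Proof of (4)

We may assume $\Sigma'\ne\Sigma$, since otherwise the left side is zero. Fix a track $Q\in\Sigma$ through $u$, and let $uv$ be its rung at $u$. Put $F_0=M\cup M(Q)$. By $(*)$ this is a forest, and each component meeting $Q$ consists of one rung and at most two pendant pairs of $M$.

Call a set $W$ of rungs of a single track in $\Sigma$ a *witness* if adding it to $F_0$ creates no cycle and no repeated pair. The forest $F_0\cup W$ can then be reduced to a matching by at most $2K+|V(W)\cap Q|$ leaf deletions. Apply (3) to each deletion. Then apply (b) to the remaining matching, for a proper subset of $\Sigma$. As $DK=o(1)$, this gives
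$$\mathbb P_{\Sigma'}(J_{F_0\cup W})=O\big(q(M)\,w(Q)\,\beta^{-|W|}e^{2D|V(W)\cap Q|}\big).\tag{5}$$

**Tracks $Q$ with $v\in S$.** Let $n_t$ count the $t$-step tracks from $u$ that end in $S$ and have fewer than $K$ elements in $S$. Among those with any given number of elements in $S$, none is an initial segment of another. Hence $\sum_tn_t\Delta^{-t}\le2K$.

Each extends in $O(t\Delta^{t-1})$ ways to a track with $2t$ elements. So the tracks $Q$ with $v\in S$ have total weight $O(TK/\Delta)=O(1/T)$. By (5) with $W=\emptyset$, they contribute $O(q(M)/T)$ to (4).

**Tracks $Q$ with $v\notin S$.** Let $C$ be the set of elements in components of $F_0$ that meet $Q$. Call the elements of $Q$ *inner* and those of $C\setminus Q$ *outer*. There are fewer than $K$ outer elements. They include $u'$, and none of them is near $Q$.

Two elements of $C$ are *tied* if they lie in the same component of $F_0$. Each element is tied to at most three others, and $|C|\le4T$.

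Let $Q'\in\Sigma$ contain $u'$. Call a rung of $Q'$ *internal* if both its ends lie in $C$. Any set of non-internal rungs is a witness. Indeed, each such rung has an end outside $C$, and by $(*)$ the $F_0$-component of that end contains no other element of $Q'$.

We assign a witness to each $Q'$, using the first applicable case below. In each case we bound $\sum\beta^{-|W|}$ over the *distinct* witnesses that arise.

1. *Some internal rung is not tied.* Take that rung. The sum is $O(T^2/\beta)$.

2. *There is no internal rung.* Take all the rungs. The sum is $O(\delta)$.

3. *The rung at $u'$ is not internal.* Take the $s$ rungs after a nearest internal rung, up to and including the rung at $u'$. They are determined by one of $O(T)$ tied pairs and two $s$-step tracks starting there, one of which ends at $u'$. The sum is $O\big(T\sum_{s\le T}\Delta^{2s-1}\beta^{-s}\big)=O(\delta)$.

In the remaining cases the rung at $u'$ is tied. The component of $u'$ is $\{u',u,v\}$ and $u\notin Q'$, so this rung is $u'v$. Write $Q'=x_1\dots x_ty_1\dots y_t$, with $u'$ in the first half.

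4. *There are successive internal rungs, with indices $i<j$, such that $\{x_i,x_j\}$ or $\{y_i,y_j\}$ consists of an outer element $o$ and an inner element $y$.* Put $s=j-i$ and take the $s-1$ rungs between them. They are determined by an $s$-step track from $o$ to $y$ and an $(s-1)$-step track from an element tied to $o$. The sum is at most
$$O(\Delta)\sum_{o\text{ outer}}\ \sum_{y\in Q}\ \sum_{1\le s\le T}p_s(y,o)=O(K\Delta\tau).$$

5. *Otherwise*, every internal rung $x_ly_l$ has $x_l$ outer and $y_l$ inner. Let $i$ and $j$ be the first and last internal indices, and put $s=t-j+i$. Take the $s-1$ rungs with index less than $i$ or greater than $j$.

   The segment $x_j\dots x_ty_1\dots y_i$ has $s$ steps. There are $O(K^2)$ choices for its ends, because $x_j$ is outer and $y_i$ is tied to an outer element. Given this segment, there are at most $s$ choices for the position of $x_t$. There are then $O(\Delta^{s-1})$ choices for $y_j\dots y_t$ and $x_i\dots x_1$ together. The sum is at most
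$$O(K^2\Delta)\max_{o\text{ outer},\ y\in Q}\ \sum_{1\le s\le T}s\,p_s(y,o)=O(K^2\Delta\tau).$$

Altogether, $\sum_W\beta^{-|W|}=O(1/K)$.

The last factor in (5) is $O(1)$ when $|V(W)\cap Q|\le K$, which includes case 1. In the other cases, $V(W)$ consists of at most four subtracks, each starting at or immediately after an element of $C$. At each step at most $2T$ of the options lie in $Q$. Hence
$$\sum_W\beta^{-|W|}2^{|V(W)\cap Q|}\le\Delta^{O(1)}(1+2T/\Delta)^{2T}=\Delta^{O(1)}.$$
So the witnesses with $|V(W)\cap Q|>K$ contribute at most $\Delta^{O(1)}(e^{2D}/2)^K=o(1/K)$ to $\sum_W\beta^{-|W|}e^{2D|V(W)\cap Q|}$.

If $E_{u'}$ occurs, then $J_W$ occurs for one of these witnesses. By (5), $Q$ therefore contributes $O(q(M)w(Q)/K)$ to (4). Summing over $Q$ gives $O(q(M)\delta/K)=O(q(M)/T)$. This proves (4), Proposition 4 and Theorem 1. ∎

## 3. Squares in labelled random regular graphs

A *labelling* of a graph assigns a label $\ell(xy)\in[m]$ to every directed edge, subject to two conditions:

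- the directed edges leaving any vertex have distinct labels;
- $\ell(xy)=\ell(x'y')$ implies $\ell(yx)=\ell(y'x')$.

A *square* is a path $v_0\dots v_{2s}$, with $s\ge1$, such that $\ell(v_{i-1}v_i)=\ell(v_{s+i-1}v_{s+i})$ for $1\le i\le s$. The *entropy* of a labelling of a regular graph is $H\big(\ell(X_1X_2)\mid\ell(X_0X_1)\big)$, where $X$ is a uniformly random non-backtracking walk.

**Theorem 5.** Fix $d\ge3$, $m$, and $0<h<2\log(d-1)$. A.a.s., every labelling of a random $d$-regular graph with entropy at most $h$ contains a square.

We sample two walks carrying the same labels. If there is no square, a positive proportion of their steps can be predicted from the rest of the graph. This gives a description of the graph shorter than most regular graphs can have.

### 3.1 Preliminaries

Asymptotic notation now refers to $n\to\infty$. All estimates are uniform over graphs and labellings, given $d,m,h$. Put
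$$b=d-1,\qquad t=\Big\lfloor\frac{\log n}{100\log d}\Big\rfloor,\qquad L=\lceil\log^6n\rceil .$$
There are $n^{dn/2}e^{-O(n)}$ $d$-regular graphs on $V=[n]$, and the configuration model is simple with probability bounded away from zero [4]. A.a.s. the random graph $G$ has the following two properties.

**(G1)** At most $\sqrt n$ vertices have a cycle in their ball of radius $10t$.

**(G2)** If $|A|\le n/2$, a uniform non-backtracking walk of length $t$ stays inside $A$ with probability $O(1/t)$.

For (G1), the expected number of such vertices in the configuration model is $O(d^{20t})=O(n^{1/5})$.

For (G2), Friedman's theorem [8] gives a constant $\mu_0<d$ such that a.a.s. all eigenvalues but the largest satisfy $|\mu|\le\mu_0$. The matrices $A_j$ counting non-backtracking walks are polynomials in $A_1$, with $A_{j+1}=A_1A_j-bA_{j-1}$ for $j\ge2$ (compare [2]). For $|\mu|\le\mu_0$, the roots of $x^2-\mu x+b$ have modulus at most a constant smaller than $b$. So the correlations between visits to $A$ decay exponentially, and Chebyshev's inequality gives (G2).

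Let $F$ be a labelled graph on $V$ of maximum degree at most $d$. Its *pair graph* $\Gamma(F)$ has vertex set $V^2$. It joins $(x,x')$ to $(y,y')$ when $xy$ and $x'y'$ are edges with $\ell(xy)=\ell(x'y')$. These two edges *underlie* the edge of $\Gamma(F)$. A graph on equally coloured pairs is also used in the lower bound of [1].

The graph $\Gamma(F)$ is undirected and has maximum degree at most $d$. A subgraph $U$ is *clean* if its vertices have $2|V(U)|$ distinct coordinates.

A pair is *generic* in $F$ if its coordinates are at distance more than $10t$ and their balls of radius $10t$ induce trees. A generic pair stays generic when edges are deleted. Let $\Gamma^*(F)$ be the subgraph of $\Gamma(F)$ induced by the generic pairs. Distinct non-backtracking walks from a pair project to distinct non-backtracking walks in each coordinate. Consequently:

**(L)** The ball of radius $5t$ in $\Gamma(F)$ about a generic pair is a clean tree.

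We say that $a$ is *linked* to $a'$ in $F$ if there is a random clean connected subgraph $U\subseteq\Gamma(F)$, containing $a,a'$ and having at most $L+1$ vertices, such that
$$\mathbb P(v\text{ is a coordinate of a remote vertex of }U)\le L^{-2}\qquad\text{for all }v\in V.$$
Here *remote* means at distance more than $t$ in $U$ from both $a$ and $a'$. Being linked is preserved when labelled edges are added to $F$.

### 3.2 Most branch points can be bypassed

An edge of $\Gamma(F)$ is *bypassed* if its ends are linked in $F$ minus its two underlying edges. A *tripod* is a vertex of $\Gamma^*(F)$ from which three otherwise disjoint paths of length at least $\sqrt t$ start in $\Gamma^*(F)$. A tripod is *exceptional* if it is incident with fewer than two bypassed edges.

**Lemma 6.** There are $o(n^2)$ exceptional tripods.

The proof combines sublinear expansion [10] with the Burton–Keane count of trifurcations [5].

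*Proof.* Fix $\epsilon>0$ and put $\psi(s)=\epsilon s/\log^2(2s)$. A *hub* is a 2-edge-connected subgraph $H\subseteq\Gamma^*(F)$, with more than one vertex, in which every nonempty set $S$ of at most half the vertices has at least $2\psi(|S|)$ boundary edges.

*Step 1: for large $n$, every edge $aa'$ of a hub $H$ is bypassed.*

Let $N=|V(H)|$. In $H'=H-aa'$, every set $S$ as above has at least $\max(2,2\psi(|S|))-1\ge\psi(|S|)$ boundary edges. Consider the lazy walk on $H'$ that crosses each incident edge with probability $1/(2d)$. Its transition probabilities $p_s$ are symmetric. Its conductance profile satisfies $\Phi(u)\ge\epsilon/(2d\log^2(2uN))$.

Morris and Peres [11, Theorem 1] prove that an irreducible chain with holding probabilities at least $1/2$ and uniform stationary distribution satisfies $|Np_s(z,z')-1|\le\zeta$ whenever
$$s\ge1+\int_{4/N}^{4/\zeta}\frac{4\,du}{u\,\Phi(u)^2}.$$
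It follows that, for some $c=c(\epsilon,d)>0$,
$$|p_s(z,z')-1/N|\le8\exp(-cs^{1/5}).$$
In particular, $1/(2N)\le p_s\le3/(2N)$ for $s\ge L/3$.

By (L), $p_t(a,a')=0$, so $1/N\le8\exp(-ct^{1/5})$. Therefore $p_t\le\vartheta:=16\exp(-ct^{1/5})$, which is smaller than any fixed power of $1/L$. Balls of radius $t$ are clean. So from any start and at any time $s\ge t$, a given $v\in V$ is a coordinate of the walk with probability at most $\vartheta$.

Let $z_0,\dots,z_L$ be the walk from $a$ conditioned to end at $a'$. Fix $i<j$. We bound the probability that $z_i$ and $z_j$ are distinct but share a coordinate. If $j-i<t$ or $\max(i,L-j)<t$, they are within distance $2t+1$ in $H$, so (L) rules this out. Otherwise use
$$\mathbb P(z_i=z,\ z_j=z')=\frac{p_i(a,z)\,p_{j-i}(z,z')\,p_{L-j}(z',a')}{p_L(a,a')}.$$
One of the three lengths is at least $L/3$, and its factor is at most $3p_L(a,a')$. One of the other two lengths is at least $t$. Summing over $z,z'$ that share a coordinate therefore gives at most $6\vartheta$.

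Similarly, for $t\le i\le L-t$, a given $v$ is a coordinate of $z_i$ with probability at most $3\vartheta$.

Thus the trace $U$ of the walk is clean with probability $1-o(1)$. Condition on this. Each $v$ is then a coordinate of a remote vertex with probability at most $6L\vartheta\le L^{-2}$. By cleanness, an edge of $U$ sharing an underlying edge with $aa'$ would have to be $aa'$ itself, which is not in $H'$. So $aa'$ is bypassed.

*Step 2: almost all tripods lie in hubs.*

Start with $\Gamma^*(F)$. While some nontrivial 2-edge-connected component is not a hub, choose a violating set $S$ and delete its boundary edges within that component. Charge these edges equally to the vertices of $S$. The sizes of the successive sets in which a vertex is charged at least halve. So the number of deleted edges is at most
$$n^2\sum_{j\ge1}\frac{2\epsilon}{(j\log2)^2}\le7\epsilon n^2.$$

Fix an integer $M$. At most $14\epsilon d^{M+1}n^2$ vertices are within distance $M$ of a deleted edge. Consider any other tripod that lies in no hub. All its edges are bridges of the remaining graph, and at least three of them lead to parts with at least $M$ vertices.

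In a rooted spanning forest, this tripod therefore has two children whose subtrees have at least $M$ vertices. The vertices with subtrees that large form a forest with at most $n^2/M$ leaves. So there are at most $n^2/M$ such tripods.

By Step 1, no tripod in a hub is exceptional. Choosing $M$ large and then $\epsilon$ small proves the lemma. ∎

### 3.3 Two walks with the same labels

Let $G$ satisfy (G1) and (G2), and fix a labelling of entropy at most $h$. Choose a non-backtracking walk $X=(X_0,\dots,X_t)$ uniformly. Then choose $Y$ uniformly among the non-backtracking walks with the same label word. Note that $Y$ is also uniformly distributed. The *spine* is the walk $Z_i=(X_i,Y_i)$ in $\Gamma(G)$.

Fix $h_1$ with $h<h_1<2\log b$, and put $\lambda=b^2e^{-h_1}>1$. Call a word *heavy* if its probability is at least $e^{-h_1t}$. The word of $X$ has entropy at most $\log m+(t-1)h$. By Markov's inequality, it is heavy with probability bounded away from zero.

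There are at least $nb^t$ walks in total, so a heavy word is carried by at least $nb^te^{-h_1t}\ge n^{0.99}$ of them. A walk is determined by its word and its $i$th vertex. Hence
$$\mathbb P(Y_i=v\mid X)\le n^{-0.99}\quad\text{whenever the word of }X\text{ is heavy}.\tag{6}$$

Call the spine *good* if its word is heavy and all pairs within distance $t$ of $Z_0$ in $\Gamma(G)$ are generic. The second condition holds if $X_0,Y_0$ are at distance more than $12t$ from each other and more than $t$ from the vertices in (G1). By (G1) and (6), there is a constant $c_1>0$ such that
$$\mathbb P(Z\text{ is good})\ge c_1,\qquad\mathbb P(Z=z)\le n^{-2}\lambda^{-t}\ \text{ for every good }z.\tag{7}$$

Fix $p<1$ with $p^2\lambda>1$. Independently of $Z$, let $F$ keep each labelled edge of $G$ independently with probability $p$.

For a constant $R$, let $\mathcal T_F(a)$ consist of the pairs linked to $a$ in $F$, together with the pairs within distance $R$ in $\Gamma(F)$ of an exceptional tripod. This set is determined by $a$ and the labelled graph $F$. Call step $i$ of the spine *guessable* if both edges underlying $Z_{i-1}Z_i$ are absent from $F$ and $Z_i\in\mathcal T_F(Z_{i-1})$.

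**Lemma 7.** There are constants $R$ and $\gamma>0$ such that
$$\mathbb E\big[\mathbf 1_{Z\text{ good}}\cdot\#\{\text{guessable steps}\}\big]\ge2\gamma t.$$

*Proof.* Fix a good spine $z$. Call an edge of $\Gamma(G)$ *open* if it lies in $\Gamma(F)$. By (L), the ball of radius $t$ about $z_0$ is a tree whose edges are open independently with probability $p^2$.

For $0\le i<t$, let $s_i(z)$ be the probability that there is an *open branch* at $z_i$, meaning an open path of length $t-i$ from $z_i$ that uses no spine edge. The probability that $z$ is the only open path of length $t$ from $z_0$ is $p^{2t}\prod_i(1-s_i(z))$. For a given $z_0$ these events are disjoint, so their probabilities, summed over all good $z$, total at most $n^2$. By (7),
$$\mathbb E\Big[\mathbf 1_{Z\text{ good}}\prod_i(1-s_i(Z))\Big]\le(p^2\lambda)^{-t}.$$
Thus, with probability at least $c_1/2$, the spine is good and $\prod_i(1-s_i)\le(p^2\lambda)^{-t/2}$. Fix such a spine.

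Since $1-s_i\ge(1-p^2)^d$, we have $\sum_is_i\ge2\sigma t$ for a constant $\sigma>0$. Call $i$ *rich* if $s_i\ge\sigma$ and $1\le i\le t-\sqrt t$. There are at least $\sigma t/2$ rich indices, and at most $t/R$ gaps between successive ones exceed $R$. So for a large constant $R$, there are at least $\sigma t/4$ triples $i<j<l$ of successive rich indices with both gaps at most $R$.

For such a triple, the following events are independent, and each has probability bounded below by a positive constant:

- the spine is open from $z_i$ to $z_l$;
- there are open branches at $z_i$ and $z_l$;
- exactly one non-spine edge at $z_j$ is open, and it starts an open branch;
- both edges underlying $z_{i-1}z_i$ are absent.

When they all hold, $z_j$ is a tripod of degree three in $\Gamma(F)$. If it is exceptional, step $i$ is guessable. Otherwise one of the two spine edges at $z_j$ is bypassed.

Whether the ends of a spine edge are linked in $F$ minus its underlying edges is independent of those two edges. So the step along that edge is guessable with probability at least $(1-p)^2$ times the probability that the edge is bypassed.

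Hence one of the steps $i,j,j+1$ is guessable with probability bounded below by a positive constant. Each step arises from at most three triples, and the lemma follows. ∎

### 3.4 Many links force a square

**Lemma 8.** Suppose that the labelling has no square. Then, uniformly over pairs $u$ generic in $G$,
$$\mathbb P(Z\text{ is good and some }Z_i\text{ is linked to }u\text{ in }G)=o(1).$$

*Proof.* Let $\mathcal E$ be this event with the extra condition that $X_0,Y_0$ are at distance more than $11t$ from both coordinates of $u$. The extra condition fails with probability $o(1)$. Let $\mathcal S$ be the set of pairs lying on spines in $\mathcal E$, and put
$$A=\{y:(y,z)\in\mathcal S\text{ for more than }\sqrt n\text{ vertices }z\},\qquad B=\{y:(x,y)\in\mathcal S\text{ for some }x\}.$$
On $\mathcal E$ we have $Y\subseteq B$. By (6), $\mathbb P(\mathcal E,\ X\not\subseteq A)\le(t+1)n^{-0.49}$. So if $A$ or $B$ has size at most $n/2$, then (G2) gives $\mathbb P(\mathcal E)=o(1)$.

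Otherwise there is a vertex $y\in A\cap B$, and we shall find a square. Choose $a=(x,y)$ and $a'=(y,z)$ in $\mathcal S$ with $\operatorname{dist}(x,z)>10t$. This is possible because there are more than $\sqrt n$ choices for $z$. Now $x,y,z$ and the two coordinates of $u$ are pairwise at distance more than $10t$.

Take spines $P\ni a$ and $P'\ni a'$ in $\mathcal E$. Take independent random subgraphs $U$ and $U'$ linking a vertex of $P$ and a vertex of $P'$, respectively, to $u$. With probability $1-O(1/L)$, no remote vertex of $U$ shares a coordinate with a vertex of $P\cup P'\cup U'$, and the same holds with $U,U'$ exchanged. Fix such an outcome, and consider the connected graph $\Omega=P\cup U\cup U'\cup P'$.

Suppose that two distinct vertices of $\Omega$ share a coordinate. Since $U$ and $U'$ are clean, neither vertex is remote. So both lie in the balls of radius $2t$ about $a$, $a'$ and $u$. Each ball is clean. By the distance condition, the only possible coincidence is between the second coordinate of a vertex near $a$ and the first coordinate of a vertex near $a'$.

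Therefore the vertices of $\Omega$ have distinct first coordinates and distinct second coordinates. Moreover, $\Omega$ never contains both $(v,w)$ and $(w,v)$, even with $v=w$.

Choose a shortest path $(x_0,y_0),\dots,(x_s,y_s)$ in $\Omega$ with $x_s=y_0$. One exists, because any path from $a$ to $a'$ qualifies, and $s\ge1$. By minimality, $x_i=y_j$ forces $|i-j|=s$. The case $x_0=y_s$ has just been excluded. Hence
$$x_0,x_1,\dots,x_s=y_0,y_1,\dots,y_s$$
is a path in $G$. Its two halves have the same labels, a contradiction. ∎

### 3.5 Proof of Theorem 5

Call $G$ *bad* if it satisfies (G1) and (G2) and has a labelling of entropy at most $h$ with no square. Fix a bad graph, such a labelling, and a constant $0<\eta<1$.

Only $o(n^2)$ pairs are not generic in $G$. Summing Lemma 8 over $u$ and using Lemma 6 gives
$$\mathbb E\big[\mathbf 1_{Z\text{ good}}\max_i|\mathcal T_F(Z_i)|\big]=o(n^2).$$
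Call step $i$ *cheap* if the spine is good, the step is guessable, and $|\mathcal T_F(Z_{i-1})|\le\eta n^2$. By Lemma 7, the expected number of cheap steps is at least $\gamma t$ for large $n$.

Sample $F$ and $r=\lfloor\gamma n/(6t)\rfloor$ independent spines. *Mark* a cheap step if neither underlying edge is used by any other spine. A good spine is a clean path, so these edges are then used at no other step at all.

Every edge of $X$ or $Y$ is uniformly distributed. So, given $F$ and one spine, a cheap step of that spine is unmarked with probability at most $4rt/(dn/2)\le\gamma/2$. The expected number of marked steps is thus at least $\gamma rt/2\ge\gamma'n$, where $\gamma'>0$ does not depend on $\eta$. Fix an outcome with at least $\gamma'n$ marked steps.

Consider the following random procedure, whose definition does not involve $G$. Every guess is uniform among the stated options.

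1. Guess $F$. For each vertex, guess its number of larger neighbours, then each such neighbour in $V$, and the two labels of each edge.
2. Guess the $r$ starting pairs.
3. Follow the spines in order, guessing at each step whether it is marked. At a marked step from $a$, guess the next pair in $\mathcal T_F(a)$. At an unmarked step, guess for each coordinate either one of its at most $d$ known neighbours or the option "new". In the latter case guess the new neighbour in $V$.
4. While some vertex has fewer than $d$ known neighbours, take the least such vertex and guess a further neighbour in $V$.

Consider the run that reproduces our fixed outcome and outputs $G$. Each edge of $G$ is discovered once, with success probability $1/n$. The exception is that the two edges of a marked step are discovered together, with success probability at least $1/(\eta n^2)$. Since $n^{2r}=e^{O(n)}$ and $rt\le n$, all other guesses succeed with probability at least $C_1^{-n}$, where $C_1$ does not depend on $\eta$.

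So every bad graph is output with probability at least $C_1^{-n}n^{-dn/2}\eta^{-\gamma'n}$. The number of bad graphs is therefore at most $(C_1\eta^{\gamma'})^nn^{dn/2}$. For small enough $\eta$, this is a vanishing fraction of all $d$-regular graphs. ∎

## 4. Proof of Theorem 2

**Edge colourings.** A nonrepetitive edge colouring is proper. So giving both directions of each edge its colour defines a labelling with no square. With at most $(d-1)^2$ colours, its entropy is at most $\log((d-1)^2-1)<2\log(d-1)$. By Theorem 5, a.a.s. no such colouring exists.

**Vertex colourings.** By enlarging $C$, we may assume that $d$ is large. Given a vertex colouring $\phi$, let $j(xy)$ be the number of neighbours $y'<y$ of $x$ with $\phi(y')=\phi(y)$. Put $s=\lceil n\log d\rceil$.

*Claim.* A.a.s., every colouring with at most $2d^2$ classes, each of size at most $14n/d^2$, has fewer than $4s$ directed edges with $j>0$.

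Suppose that some such colouring has at least $4s$ of them. By considering a random vertex subset, we find $s$ of them that all go from some set to its complement. For each such $xy$, take as its *reference* the directed edge from $x$ into the class of $y$ that has $j=0$. As undirected edges, the $s$ chosen edges are distinct from each other and from all the references.

In the configuration model, fix the colouring, the $s$ half-edges and their reference half-edges. Expose the references first, and then the chosen half-edges one at a time. Each chosen half-edge is paired into its required class with probability at most $(14n/d)/(dn-4s)\le28/d^2$. The union bound is
$$(2d^2)^n\binom{dn}{s}d^s\Big(\frac{28}{d^2}\Big)^s\le(2d^2)^n\Big(\frac{28e}{\log d}\Big)^s=o(1)$$
for large $d$. This proves the claim.

Let $k=\lfloor d^2-C_2d\log^2d\rfloor\ge d^2/2$, where $C_2$ is a large absolute constant. Suppose that $G$ satisfies the claim and has a nonrepetitive $k$-colouring. Split each class larger than $7n/k$ into classes of size between $3n/k$ and $7n/k$. The resulting colouring $\phi$ is nonrepetitive, and the claim applies to it.

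If the unsplit classes cover $\mu n$ vertices, the colour of a uniform vertex has entropy at most
$$\mu\log(k/\mu)+(1-\mu)\log(k/3)\le\log k,$$
because $\mu\log(1/\mu)\le1-\mu$. Define
$$\ell(xy)=\big(\phi(x),\phi(y),j(xy),j(yx)\big).$$
This is a labelling, and its number of labels is bounded in terms of $d$. It has no square, since a square $v_0\dots v_{2r}$ would make $v_1\dots v_{2r}$ repetitive under $\phi$.

On a uniform directed edge, $j$ takes at most $d$ values and is nonzero with probability $O(\log d/d)$. So its entropy is $O(\log^2d/d)$. Since $\ell(X_0X_1)$ determines $\phi(X_1)$, the labelling has entropy at most
$$\log k+O(\log^2d/d).$$
For large $C_2$, this bound is a constant smaller than $2\log(d-1)$. By Theorem 5, a.a.s. no such labelling exists. Hence a.a.s. $\pi(G)>k$. ∎
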